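\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}

\newtheorem{rem}{Remark}[section]
\newtheorem{prop}[rem]{Proposition}
\newtheorem{lemma}[rem]{Lemma}
\newtheorem{defi}[rem]{Definition}
\newtheorem{theorem}[rem]{Theorem}

\newcommand{\bprf}{{\it Proof.~}}
\newcommand{\erem}{\hfill $\square$}
\newcommand{\ra}{\rightarrow}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Ho}{\mathcal{H}}
\newcommand{\SH}{\mathcal{SH}}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\Th}{\mathrm{Th}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cof}{\mathrm{cofib}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\begin{document}
\title{Motivic homotopy types of smooth affine varieties}
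\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A smooth variety has no motivic cohomology in bidegrees $(p,q)$ with
$p>2q$. We prove that, in characteristic zero and up to
$\PP^1$-suspension, a finite motivic spectrum is the spectrum of a
smooth affine variety if and only if its products with smooth projective
varieties satisfy this vanishing. Over any field, every finite motivic
space becomes a smooth affine variety after smashing with a suitable
motivic sphere. We also determine exactly which motivic spheres are
smooth schemes.
\end{abstract}

\maketitle

\section{Introduction}
The motivic homotopy category of Morel and Voevodsky \cite{MV} is built
from smooth schemes by adding homotopy colimits. It is a basic problem
to decide which of its objects are again smooth schemes. Asok, Doran and
Fasel \cite{ADF} posed it for the spheres $S^i\wedge\Gm^{\wedge j}$. For
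$i=j$ and $i=j-1$ these are affine quadrics. For $i>j$ they are not
smooth schemes, because the motivic cohomology $H^{p,q}$ of a smooth
scheme vanishes for $p>2q$. The range $i<j-1$ was left open there. Asok,
Dubouloz and {\O}stv{\ae}r \cite{ADO} took up the problem for general
motivic spaces, and proved that the $\PP^1$-suspension of a pointed
smooth affine scheme is again a smooth affine scheme. So the property of
having a smooth affine model persists under $\PP^1$-suspension, and one
can ask which objects eventually acquire it.

We answer this question in characteristic zero. Let $E$ be a finite
motivic spectrum. Then $(\PP^1)^{\wedge n}\wedge E$ is the suspension
spectrum of a pointed smooth affine variety for some $n$ if and only if
\begin{equation}\label{vanishing}
H^{p,q}(E\wedge P_+,\Z)=0\quad\mbox{for all $p>2q$ and all smooth
projective $P$}
\end{equation}
(Theorem \ref{main}). The variety is a model of $E$ itself, with no
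additional summand. We do not bound $n$, and we do not decide in general
which spaces are smooth schemes before suspension.

In {\it Section \ref{modifications}} we recall the construction of
\cite{ADO} and we give a smooth model for the fibre of a morphism. In
both cases the model maps to a known variety by a morphism which is an
equivalence away from a closed subset, and the difference is read off
from the exceptional locus. In {\it Section \ref{cubes}} we deduce that
over any field every finite pointed motivic space becomes a smooth
affine variety after smashing with enough copies of $\Gm$ and $\PP^1$
(Theorem \ref{unstable}). In {\it Section \ref{stable}} we use
\eqref{vanishing} to remove the copies of $\Gm$ one at a time. In {\it
Section \ref{spheres}} we treat the spheres, for which no further
suspension is needed: $S^i\wedge\Gm^{\wedge j}$ is a smooth affine
hypersurface whenever $1\leq i\leq j$. This leads to a complete answer
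to the question of \cite{ADF}.

\section{Affine modifications}\label{modifications}
Let $k$ be a field and $\pt=\mathrm{Spec}\,k$. Smooth schemes are
separated and of finite type over $k$. They may be empty or have
components of different dimensions, while varieties are integral. We
denote by $\Ho(k)$, $\Ho_\bullet(k)$ and $\SH(k)$ the
$\infty$-categories of motivic spaces, pointed motivic spaces and
motivic spectra. All colimits are homotopy colimits, and $Z/W$ is the
cofibre of $W_+\ra Z_+$. We put $\Sigma=S^1\wedge-$ and
$$T=\A^1/(\A^1\setminus 0)\simeq\PP^1\simeq\Sigma\Gm,\qquad
T^c=T^{\wedge c}.$$
In $\SH(k)$ we omit the symbol $\Sigma^\infty$ and we write $\one$ for
the sphere spectrum. For a smooth scheme $Y$, let $\wt Y$ be the fibre
of $Y_+\ra\one$. If $Y$ has a rational point $y$, then
$Y_+\simeq\one\oplus\wt Y$ and $\wt Y$ is the suspension spectrum of
$(Y,y)$.

\begin{defi}
A morphism $f:Y\ra\A^c$ from a smooth scheme is \textbf{transversal} if
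it is smooth at every point of $Y_0=f^{-1}(0)$. Its \textbf{collapse
map} is
$$\gamma_f:Y_+\ra Y/(Y\setminus Y_0)\simeq T^c\wedge Y_{0+}.$$
\end{defi}
The last equivalence is homotopy purity \cite[\S3, Theorem 2.23]{MV},
with the normal bundle trivialized by $df$. It is given by a functorial
zigzag, so it is natural for morphisms over $\A^c$.

\begin{lemma}\label{comparison}
Let $p:Y\ra A$ be a morphism of smooth schemes and let $f:A\ra\A^c$ be
such that $f$ and $fp$ are transversal. If $Y\setminus Y_0\ra A\setminus
A_0$ is an equivalence in $\Ho(k)$, then
$$\begin{array}{ccc}
Y_+&\ra&T^c\wedge Y_{0+}\\
\downarrow&&\downarrow\\
A_+&\ra&T^c\wedge A_{0+}
\end{array}$$
is a pushout. In particular $A/Y\simeq T^c\wedge(A_0/Y_0)$, naturally in
$p$.
\end{lemma}
\bprf The rows are the quotient maps by $(Y\setminus Y_0)_+$ and
$(A\setminus A_0)_+$, and $p$ identifies these two spaces.\erem

Let $W\subset Z$ be a closed immersion of smooth affine schemes, with
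ideal $\mathcal I$. The affine deformation space
$$D(Z,W)=\mathrm{Spec}\ \OO(Z)[t,\mathcal I t^{-1}]$$
is functorial in the pair $(Z,W)$. The morphism $D(Z,W)\ra Z\times\A^1$
is an isomorphism over $t\neq0$, and the fibre $t=0$ is the normal
bundle of $W$. If $Z$ and $W$ are smooth over a scheme $S$, then
$D(Z,W)$ is smooth over $S\times\A^1$ and its formation commutes with
base change on $S$.

\begin{prop}{\rm (\cite{ADO})}\label{suspension}
Let $Y\subset\A^m$ be a smooth closed subscheme with a rational point
$y$. Then the smooth affine variety $D(\A^m,Y)$ is equivalent to
$T\wedge(Y,y)$ in $\Ho_\bullet(k)$.
\end{prop}
\bprf The morphism $\A^1=D(y,y)\ra D=D(\A^m,Y)$ is an equivalence over
$t\neq0$. Lemma \ref{comparison} gives $D\simeq D/\A^1\simeq
T\wedge(Y/y)$.\erem

The next lemma rests on an argument of Mohan Kumar \cite{MK}.

\begin{lemma}\label{ci}
Let $W\ra Z$ be a morphism of smooth affine schemes. There are a vector
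bundle $W'\ra W$ and a transversal morphism $h:Z\times\A^m\ra\A^r$, with
$r\geq1$, whose zero scheme is isomorphic to $W'$ over $Z$ and lies in
$Z\times\A^{m-1}\times0$.
\end{lemma}
\bprf Embed $W$ in $Z\times\A^a$ over $Z$, with normal bundle $N$, and
choose $N'$ with $N\oplus N'\cong\OO^b$. The total space $W'$ of $N$ is
closed in $Z\times\A^{a+b}$, and its normal bundle is the pullback of
$N\oplus N'$. Let $\mathcal I$ be its ideal and let $h_1,\ldots,h_b$
lift a basis of $\mathcal I/\mathcal I^2$. By Nakayama's lemma the ideal
$\mathcal I/(h_1,\ldots,h_b)$ is generated by an idempotent, which we
lift to $e\in\mathcal I$. If $s$ is a new variable, then
$$(\mathcal I,s)=(h_1,\ldots,h_b,\,e+(1-e)s).$$
These are $b+1$ equations for a smooth subscheme of codimension
$b+1$.\erem

Our second construction is a variant of the affine modifications of
Kaliman and Zaidenberg \cite{KZ}.

\begin{defi}
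Let $A$ be an affine space and let $f:A\ra\A^c$, $c\geq1$, and
$h:A\ra\A^r$ be such that $f$ and $(f,h)$ are transversal. We put
$$Y(f,h)=\{(a,M)\in A\times\Mat_{r\times c}\ :\ Mf(a)=h(a)\}.$$
\end{defi}

\begin{lemma}\label{Yfh}
Let $X=\{f=0\}$, $W=\{f=h=0\}$ and $Y=Y(f,h)$. The morphisms $Mf-h$ and
$(f,Mf-h)$ are transversal on $A\times\Mat_{r\times c}$. Thus $Y$ is
smooth and $f$ is transversal on $Y$, with zero scheme
$W\times\Mat_{r\times c}$. Moreover:\\
$\bullet$ $A/Y\simeq T^c\wedge(X/W)$ in $\Ho_\bullet(k)$;\\
$\bullet$ there is a fibre sequence $\wt Y\ra T^c\wedge W_+\ra T^c\wedge
X_+$ in $\SH(k)$, whose first map is induced by $\gamma_f$;\\
$\bullet$ $Y$ has a rational point if $A\setminus X$ has one.
\end{lemma}
\bprf Where $f\neq0$, the derivative of $Mf-h$ with respect to $M$ is
surjective. Where $f=h=0$, the differential of $(f,Mf-h)$ is
$(df,M\,df-dh)$, which is surjective too. Over $A\setminus X$ the
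projection $Y\ra A$ is a torsor under a vector bundle. So it is an
equivalence there, and it is surjective on rational points. We now apply
Lemma \ref{comparison}. The fibre sequence comes from comparing the
vertical fibres of the square, since $A_+\simeq\one$.\erem

\begin{prop}\label{onemorphism}
Let $j:W\ra Z$ be a morphism of smooth affine schemes. There are a
smooth affine scheme $Y$ with a rational point, a transversal morphism
$f:Y\ra\A^c$ with $c\geq1$, and a morphism $g:f^{-1}(0)\ra W$, such that
$$\wt Y\xrightarrow{\ (T^c\wedge g)\circ\gamma_f\ }T^c\wedge
W_+\xrightarrow{\ T^c\wedge j\ }T^c\wedge Z_+$$
is a fibre sequence in $\SH(k)$.
\end{prop}
\bprf By Lemma \ref{ci} for $Z\ra\pt$, a vector bundle $Z'$ over $Z$ is
the zero scheme of a transversal morphism $f$ on some $\A^m$. Lift $j$
to $Z'$ by the zero section. By the same lemma, a vector bundle over $W$
is the zero scheme of a transversal morphism $h$ on $Z'\times\A^{m'}$.
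Extend $h$ to $\A^{m+m'}$ and take $Y=Y(f,h)$. It has a rational point
because $Z'$ lies in a hyperplane.\erem

\section{Cubes and finite motivic spaces}\label{cubes}
In this section $k$ is still arbitrary. The main result is Theorem
\ref{unstable}.

\begin{defi}
A motivic space is \textbf{finite} if it lies in the closure of the
smooth schemes under finite colimits. A motivic spectrum is
\textbf{finite} if it lies in the smallest stable subcategory of
$\SH(k)$ containing $T^n\wedge X_+$ for all smooth $X$ and all $n\in\Z$.
A spectrum $E$ is \textbf{realizable} if $T^n\wedge E\simeq\wt Y$ for
some $n\in\Z$ and some smooth affine scheme $Y$ with a rational point.
\end{defi}

\begin{rem}\label{largen}{\rm By Proposition \ref{suspension}, if $E$ is
realizable then for all large $n$ the spectrum $T^n\wedge E$ is the
suspension spectrum of a pointed smooth affine variety.\erem}\end{rem}

Put $[n]=\{1,\ldots,n\}$. An $n$-cube $X_\bullet$ is a commutative
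diagram of smooth affine schemes $X_I$, $I\subset[n]$, with morphisms
$X_J\ra X_I$ for $I\subset J$. We write $C(X_\bullet)\in\Ho_\bullet(k)$
for the total cofibre of $I\mapsto X_{I+}$. It can be computed by taking
cofibres in one direction at a time, in any order.

\begin{lemma}\label{strict}
If $F$ is a finite pointed motivic space, then $\Sigma F\simeq
C(X_\bullet)$ for some $n$-cube $X_\bullet$ with $n\geq1$.
\end{lemma}
\bprf Let $\mathcal P$ be the $\infty$-category of presheaves of spaces
on smooth affine schemes. Call a presheaf finite if it lies in the
closure of the representable ones under finite colimits. Such presheaves
are compact. The category $\Ho(k)$ is the localization $L:\mathcal
P\ra\Ho(k)$ at a set of maps between finite presheaves, which impose
affine Nisnevich excision and $\A^1$-invariance \cite{AHW1}.

\textbf{Reduction to presheaves.} Let $G$ be a finite presheaf. The
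$L$-equivalences $G\ra G'$ with $G'$ finite form a category with finite
colimits, hence a filtered one. Let $G^\infty$ be the colimit of the
$G'$. If $A\ra B$ is an $L$-equivalence of finite presheaves, any map
$A\ra G^\infty$ factors through some $G'$, and then extends to $B$ by
means of $G'\sqcup_AB$. The same holds for the iterated codiagonals of
$A\ra B$. Therefore $G^\infty$ is local and $G^\infty=LG$. It follows
that a map from a finite presheaf to $LG$ factors through some $G'$, so
the images of finite presheaves under $L$ are closed under pushouts.
They include all smooth schemes, by Zariski descent. Hence $F\simeq LG$
with $G$ finite.

\textbf{Reduction to posets.} A finite presheaf is obtained from the
empty one by attaching finitely many cells along maps $V\times
S^{m-1}\ra G$, with $V$ representable and $m\geq0$. We show by induction
that it is the colimit of a diagram of representables on a finite poset.
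Suppose $G=\mathrm{colim}_{p\in\Pi}X_p$. Then $G(V)$ is the nerve of the
poset $\Pi_V$ of pairs $(p,V\ra X_p)$. By simplicial approximation, the
attaching map is represented by an order preserving map
$\alpha:S\ra\Pi_V$, where $S$ is a finite poset whose nerve is an
$(m-1)$-sphere. Let $\Pi'$ be the Grothendieck construction of
$\Pi\leftarrow S\ra\{\infty\}$. It is a finite poset with underlying set
$\Pi\sqcup S\sqcup\{\infty\}$. Extend the diagram by the constant value
$V$ on $S\sqcup\{\infty\}$, with the morphisms $V\ra X_p$ given by
$\alpha$. The colimit over $\Pi'$ is the pushout of $G\leftarrow V\times
S^{m-1}\ra V$, as required.

\textbf{The cube.} We have $F\simeq\mathrm{colim}_{p\in\Pi}X_p$, and
$\Pi\neq\emptyset$ since $F$ is pointed. Identify the set $\Pi$ with
$[n]$. Put $X_\emptyset=\pt$, put $X_I=X_{\min I}$ if $I$ is a nonempty
chain, and put $X_I=\emptyset$ otherwise. The functor $I\mapsto\min I$
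on nonempty chains is cofinal, because the chains with $\min I\geq p$
form the barycentric subdivision of the contractible poset $\Pi_{\geq
p}$. No arrow goes from a chain to a non-chain, so the empty vertices do
not change the colimit. Thus $\mathrm{colim}_{I\neq\emptyset}X_I\simeq
F$ and $C(X_\bullet)\simeq\cof(F_+\ra\pt_+)\simeq\Sigma F$.\erem

If $Z$ is a scheme over $\A^r$, with coordinate functions
$g_1,\ldots,g_r$, and $J\subset[r]$, we write $Z^J=\{g_j=0\mbox{ for all
}j\in J\}$. The next two lemmas first trade the directions of a cube for
such functions, and then eliminate the functions.

\begin{lemma}\label{trade}
Let $Z_\bullet$ be an $m$-cube of schemes smooth over $\A^r$, with
$m\geq1$. There is an $(m-1)$-cube $D_\bullet$ of schemes smooth over
$\A^{r+1}$ such that the associated $(m+r)$-cubes satisfy
$$\Sigma\,C(D_\bullet^\bullet)\simeq T\wedge C(Z_\bullet^\bullet).$$
\end{lemma}
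\bprf For $I\subset[m-1]$ put $W_I=Z_{I\cup\{m\}}$. By induction on
$|I|$ choose finite dimensional subspaces $L_I\subset\OO(W_I)$ which
generate these algebras and are mapped into each other by pullback.
Replace $Z_I$ by $Z_I\times L_I^\vee$ for $I\subset[m-1]$. This does not
change the total cofibre, and it makes every $W_I\ra Z_I$ a closed
immersion.

Let $D_I=D(Z_I,W_I)$, with the new function $g_{r+1}=t-1$. For
$J\subset[r]$ we have $D_I^{J\cup\{r+1\}}=Z_I^J$, and the composite
$Z_I^J\ra D_I^J\ra Z_I^J\times\A^1$ is an equivalence. Together with
Lemma \ref{comparison} for the function $t$, this gives
$$\Sigma(D_I^J/Z_I^J)\simeq(Z_I^J\times\A^1)/D_I^J\simeq
T\wedge(Z_I^J/W_I^J),$$
naturally in $(I,J)$. It remains to take total cofibres.\erem

\begin{lemma}\label{eliminate}
Let $X$ be a smooth affine scheme with functions $g_1,\ldots,g_n$,
$n\geq1$, such that $(g_j)_{j\in J}$ is transversal for every
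$J\subset[n]$. There are a pointed smooth affine scheme $Y$ and an
integer $b\geq1$ with $\Sigma^nY\simeq T^b\wedge C(X^\bullet)$.
\end{lemma}
\bprf We may replace $X$ by a vector bundle over it. By Lemma \ref{ci}
for $X\ra\A^n$, we may then assume that $X$ is the zero scheme of a
transversal morphism $f:A=\A^n\times\A^m\ra\A^c$, that it lies in a
hyperplane, and that the $g_j$ are the first coordinates of $A$.

Let $Y=Y(f,g_n)$. For $J\subset[n-1]$, the scheme $Y^J$ is obtained by
the same construction from the affine space $A^J$. By Lemma \ref{Yfh},
$Y$ has a rational point, the functions $g_1,\ldots,g_{n-1}$ on $Y$
satisfy the hypothesis of the present lemma, and
$$A^J/Y^J\simeq T^c\wedge(X^J/X^{J\cup\{n\}}).$$
This is natural in $J$ by Lemma \ref{comparison}. If $n=1$, it says that
$\Sigma Y\simeq T^c\wedge C(X^\bullet)$. If $n\geq2$, the total cofibre
of $J\mapsto A^J_+$ is contractible, so $\Sigma\,C(Y^\bullet)\simeq
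T^c\wedge C(X^\bullet)$ and we conclude by induction on $n$.\erem

\begin{theorem}\label{unstable}
Let $k$ be any field and let $F$ be a finite pointed motivic space.
There are $a,b\geq0$ such that $\Gm^{\wedge a}\wedge T^b\wedge F$ is
equivalent in $\Ho_\bullet(k)$ to a pointed smooth affine variety.
\end{theorem}
\bprf Take the $n$-cube of Lemma \ref{strict} and apply Lemma
\ref{trade} $n$ times. We get an affine scheme $X$, smooth over $\A^n$,
with $\Sigma^nC(X^\bullet)\simeq T^n\wedge\Sigma F$. Lemma
\ref{eliminate} gives a pointed smooth affine scheme $Y$ with
$\Sigma^{2n}Y\simeq T^{b}\wedge\Sigma F$ for some $b$. Smashing with
$\Gm^{\wedge2n}$ we obtain
$$T^{2n}\wedge Y\simeq\Gm^{\wedge(2n-1)}\wedge T^{b+1}\wedge F.$$
The left side is a smooth affine variety by Proposition
\ref{suspension}.\erem

We will use twice the following fact \cite[Theorem 5.2]{Voe}: if $F$ is
a finite pointed motivic space and $G$ is any pointed motivic space,
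then
\begin{equation}\label{colim}
[F,G]_{\SH(k)}=\mathrm{colim}_n\,[T^n\wedge F,T^n\wedge
G]_{\Ho_\bullet(k)}.
\end{equation}

\begin{prop}\label{desuspension}
If $E$ is a finite spectrum, then $\Sigma^{-a}E$ is realizable for some
$a\geq0$.
\end{prop}
\bprf Consider the spectra $T^{-n}\wedge F$ with $F$ a finite pointed
space. They are closed under cofibres by \eqref{colim}, and under
$\Sigma^{-1}=T^{-1}\wedge\Gm\wedge-$. So $E$ is one of them, and Theorem
\ref{unstable} applies.\erem

\section{Motivic cohomology and the realizable spectra}\label{stable}
In this section $k$ has characteristic zero, and maps are taken in the
homotopy category of $\SH(k)$. We first describe a class of maps whose
fibres are realizable. Then we show that every map to a Thom space over
a smooth projective variety is in this class. This allows us to cancel
such a Thom space when it occurs as a direct summand.

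\subsection{Geometric maps}
A \emph{pair} is a smooth quasi-projective scheme $V$ with an open
subscheme $U$. We denote the pair and its spectrum by $V/U$. Disjoint
unions of pairs give direct sums, and the pair $(V\times V')/(U\times
V'\cup V\times U')$ gives the smash product. Thus $Y_+$, the spheres
$T^n$ for $n\geq0$, and the Thom spaces of vector bundles are pairs. A
\emph{partial morphism} $V/U\ra V'/U'$ is a morphism from an open and
closed subscheme $V_1\subset V$ to $V'$ which sends $U\cap V_1$ into
$U'$. It induces a map of spectra which is zero on the other components.

\begin{defi}
A map between the spectra of two pairs is \textbf{linear} if it is an
integral linear combination of partial morphisms. A map $\varphi:A\ra B$
between the spectra of two pairs is \textbf{geometric} if, for some
$n\geq0$, we have $T^n\wedge\varphi=as^{-1}b$ for linear maps
$$T^n\wedge A\xrightarrow{\ b\ }C\xleftarrow{\ s\ }C'\xrightarrow{\ a\
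}T^n\wedge B$$
with $s$ invertible in $\SH(k)$.
\end{defi}

To such a presentation we attach the linear map
\begin{equation}\label{sigma}
\sigma:(T^n\wedge A)\oplus C'\ra C\oplus(T^n\wedge B),\qquad
(x,y)\mapsto(bx-sy,\ ay).
\end{equation}
The first projection identifies the fibre of $\sigma$ with that of
$T^n\wedge\varphi$. This is the usual linearization of noncommutative
rational expressions (cf.\ \cite{Cohn}).

\begin{rem}\label{closure}{\rm Geometric maps are closed under sums,
differences, direct sums and smash products with pairs. They are closed
under composition, because
$$a_2s_2^{-1}b_2a_1s_1^{-1}b_1=\begin{pmatrix}0&a_2\end{pmatrix}
\begin{pmatrix}s_1&0\\-b_2a_1&s_2\end{pmatrix}^{-1}
\begin{pmatrix}b_1\\0\end{pmatrix}.$$
If a geometric map $\varphi$ is invertible, then so is $\sigma$, and
$T^n\wedge\varphi^{-1}$ is a matrix entry of $\sigma^{-1}$. Hence
$\varphi^{-1}$ is geometric. The purity equivalence is a zigzag of
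morphisms of pairs through the deformation space, so it is geometric,
and so are the collapse maps $\gamma_f$.\erem}\end{rem}

Let $V/U$ be a pair with $V$ affine, and let $f_1,\ldots,f_r$ be
functions whose common zero set is $V\setminus U$. We put
$$\wh V=\Big\{(v,u,z)\in V\times\A^r\times\A^1\ :\ \sum
u_if_i(v)=z(1-z)\Big\}.$$
The projection $p:\wh V\ra V$ is smooth and has the section $s_0$ given
by $u=0$, $z=0$. The complement of $p^{-1}(U)$ is the disjoint union of
the closed sets $Z_i=\{f=0,\ z=i\}$, $i=0,1$. By Zariski excision we get
a geometric map
$$\kappa:\ \wh V_+\ra\wh V/(\wh V\setminus Z_1)\xleftarrow{\ \sim\ }(\wh
V\setminus Z_0)/p^{-1}(U)\xrightarrow{\ p\ }V/U,$$
and $\kappa s_0=0$.

\begin{lemma}\label{double}
The map $(p,\kappa):\wh V_+\ra V_+\oplus V/U$ is invertible. In
particular $\kappa$ has a geometric section.
\end{lemma}
\bprf The map is already defined in $\SH(V)$. By the localization
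theorem \cite{MV,Hoy17}, it suffices to check that it is invertible
after base change to $U$ and to the reduced complement $Z$. Over $U$ the
object $V/U$ vanishes and $p$ is a Zariski locally trivial bundle of
affine spaces. Over $Z$ the scheme $\wh V$ consists of two copies of
$\A^r_Z$, and the map becomes $(x_0,x_1)\mapsto(x_0+x_1,x_1)$ on
$\one\oplus\one$.\erem

\subsection{The fibre of a geometric map}

\begin{lemma}\label{several}
Let $j_i:W\ra Z_i$, $1\leq i\leq N$, be morphisms of smooth affine
schemes, where $W$ has a rational point. There are a smooth affine
scheme $Y$ with a rational point and a geometric map $Y_+\ra T^n\wedge
W_+$ which identifies $\wt Y$ with the fibre of $T^n\wedge\wt
W\ra\bigoplus_iT^n\wedge\wt Z_i$.
\end{lemma}
\bprf Apply Proposition \ref{onemorphism} to $j_1$. We get $Y$, $f$ and
$g$, and a geometric map $\pi=(T^c\wedge g)\gamma_f$. The maps $W_+\ra
Z_{1+}$ and $\wt W\ra\wt Z_1$ have the same fibre, so this settles the
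case $N=1$.

Let $i\geq2$. By Lemma \ref{ci}, a vector bundle over $Z_i$ is the zero
scheme of a transversal morphism $h$ on some $\A^m$. Let $t$ be the
projection $\A^m\times\A^c\ra\A^c$ and put
$$Q_i=Y(t,h)=\{(a,t,M):Mt=h(a)\}.$$
By Lemma \ref{Yfh}, $\gamma_t$ identifies $\wt Q_i$ with $T^c\wedge\wt
Z_i$. Extend $j_ig:f^{-1}(0)\ra Z_i\subset\A^m$ to a morphism
$x:Y\ra\A^m$. Since $h\circ x$ vanishes on the scheme $f^{-1}(0)$, we
have $h\circ x=Mf$ for a matrix $M$ of functions on $Y$. So $(x,f,M)$ is
a morphism $Y\ra Q_i$ over $\A^c$. By naturality of the collapse maps,
the induced map $\wt Y\ra\wt Q_i\simeq T^c\wedge\wt Z_i$ is $(T^c\wedge
j_i)\pi$. The required fibre, smashed with $T^c$, is therefore the fibre
of $\wt Y\ra\bigoplus_{i\geq2}\wt Q_i$. We conclude by induction on
$N$.\erem

\begin{prop}\label{fibre}
Let $\varphi:A\ra B$ be geometric. There are a smooth affine scheme $Y$
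with a rational point and a geometric map $\pi:Y_+\ra T^n\wedge A$ such
that
$$\wt Y\xrightarrow{\ \pi\ }T^n\wedge A\xrightarrow{\ T^n\wedge\varphi\
}T^n\wedge B$$
is a fibre sequence. In particular the fibre of $\varphi$ is realizable.
\end{prop}
\bprf We may replace $\varphi$ by $T^n\wedge\varphi$. We may also
replace it by another map $A'\ra B'$, provided that some geometric map
$A'\ra A$ identifies the two fibres. By \eqref{sigma} we may therefore
assume that $\varphi$ is linear.

\textbf{Removing the open subschemes.} Write $A=V/U$ and $B=V'/U'$. A
quasi-projective scheme carries a torsor under a vector bundle whose
total space is affine \cite{Jou}, and morphisms from affine schemes lift
to this torsor. So we may assume that $V$ and $V'$ are affine. Choose
functions $f'_j$ with zero set $V'\setminus U'$. For each of the
finitely many partial morphisms $g$ occurring in $\varphi$, the zero set
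of the $g^*f'_j$ lies in $V\setminus U$. After replacing the $f_i$ by
powers, we thus have $f_i=\sum_ja_{ij}\,g^*f'_j$ on the domain of $g$.
Then
$$\wh g(v,u,z)=\Big(g(v),\ \big(\textstyle\sum_iu_ia_{ij}\big)_j,\
z\Big)$$
is a partial morphism $\wh V\ra\wh V'$ over $g$. It satisfies $\wh
g^{-1}(Z'_i)\subset Z_i$ for $i=0,1$, so $\kappa'\wh g=g\kappa$. Let
$\wh\varphi$ be the corresponding linear combination of the $\wh g$, and
consider the linear map
$$\wh V_+\oplus V'_+\ra\wh V'_+\oplus V_+,\qquad(x,y)\mapsto(\wh\varphi
x+s'_0y,\ px).$$
By Lemma \ref{double} it is isomorphic to a map
$$V_+\oplus A\oplus V'_+\ra V'_+\oplus B\oplus
V_+,\qquad(v,\alpha,y)\mapsto(\varphi_0v+y,\ \varphi\alpha,\ v).$$
So $\kappa$ identifies its fibre with that of $\varphi$. We may now
assume that $\varphi=\sum_{l=1}^N\epsilon_lg_l:W_+\ra Z_+$, where $W$
and $Z$ are affine, $\epsilon_l=\pm1$, and the $g_l$ are partial
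morphisms.

\textbf{Removing the coefficients.} Let $W'$ be the disjoint union of
$N+2$ copies of $W$, and denote the projections $W'_+\ra W_+$ by
$x,x',x_1,\ldots,x_N$. Consider the map from $W'_+$ with the $N+2$
components
$$x+x',\qquad x_l+x'\ \ (\epsilon_l=1),\qquad x_l+x\ \
(\epsilon_l=-1),\qquad\sum_lg_lx_l.$$
The first $N+1$ components, together with $x$, form an automorphism of
$W'_+$, and on their fibre we have $x_l=\epsilon_lx$. So $x$ identifies
the fibre of the whole map with that of $\varphi$. Each component is a
single partial morphism on $W'$. Add a point to $W'$ and to each target,
and send to this point everything on which the partial morphism is not
defined. The reduced spectrum of $W'\sqcup\pt$ is $W'_+$, and likewise
for the targets, so Lemma \ref{several} finishes the proof.\erem

\subsection{Maps to Thom spaces}

\begin{defi}
A pair $B$ is \textbf{good} if every map $A\ra T^n\wedge B$ in $\SH(k)$,
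where $A$ is a pair and $n\geq0$, is geometric.
\end{defi}
Goodness is preserved by geometric isomorphisms and by smashing with
$T$.

For the pair $T^n=\A^n/(\A^n\setminus0)$, the scheme $\wh V$ is the
quadric $Q_{2n}=\{\sum u_iv_i=z(1-z)\}$. We need two known results on
it.

\begin{theorem}\label{quadric}
Let $n\geq1$.\\
{\rm (i) (\cite{ADF})} The scheme $Q_{2n}\setminus Z_1$ is
$\A^1$-contractible. Hence, by purity, $\kappa:Q_{2n}\ra T^n$ is an
equivalence in $\Ho(k)$.\\
{\rm (ii) (\cite[\S4.2]{AHW2})} Every map in $\Ho(k)$ from a smooth
affine scheme to $Q_{2n}$ is represented by a morphism of schemes.
\end{theorem}

\begin{lemma}\label{spheregood}
The pairs $T^q$, $q\geq0$, are good.
\end{lemma}
\bprf Let $\varphi:V/U\ra T^q$ be a map. As above we may assume that $V$
is affine. Write $\kappa_n$ for the map $\kappa$ of $Q_{2n}$. By
\eqref{colim}, for large $n$ the map $T^n\wedge\varphi\kappa$ comes from
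$\Ho_\bullet(k)$, and then so does
$$(T^n\wedge\varphi)\circ(\kappa_n\wedge\kappa):(Q_{2n}\times\wh
V)_+\ra T^{n+q}.$$
By Theorem \ref{quadric}, this map is $\kappa_{n+q}\circ e$ for a
morphism $e:Q_{2n}\times\wh V\ra Q_{2(n+q)}$. So it is geometric. By
Lemma \ref{double}, $\kappa_n\wedge\kappa$ has a geometric section.
Hence $T^n\wedge\varphi$ is geometric, and so is $\varphi$.\erem

\begin{lemma}\label{extension}
Let $B'\xrightarrow{\iota}B\xrightarrow{q}B''$ be a fibre sequence of
spectra of pairs, with $q$ geometric. If $B'$ and $B''$ are good, then
$B$ is good.
\end{lemma}
\bprf The hypotheses are preserved by smashing with $T$, so it is enough
to consider a map $\varphi:A\ra B$. Since $B''$ is good, the map
$$A\oplus B\ra B'',\qquad(x,y)\mapsto q(y-\varphi x)$$
is geometric. Let $(\pi_A,\pi_B):Y_+\ra T^n\wedge(A\oplus B)$ be the
model of its fibre given by Proposition \ref{fibre}. We omit $T^n$ from
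the notation. The automorphism $(x,y)\mapsto(x,y-\varphi x)$ of $A\oplus
B$ shows that there is a map $r:\wt Y\ra B'$ such that
$(\pi_A,r):\wt Y\ra A\oplus B'$ is invertible and
$$\pi_B=\varphi\pi_A+\iota r\quad\mbox{on }\wt Y.$$
Extend $r$ to $Y_+=\one\oplus\wt Y$. The extension is geometric because
$B'$ is good. Let $\varepsilon:Y_+\ra\one$ be the structure map. Then
$$\theta=(\pi_A,r,\varepsilon):Y_+\ra A\oplus B'\oplus\one$$
is a geometric isomorphism. The restriction of $\theta^{-1}$ to $A$
factors through $\wt Y$, is killed by $r$, and is a section of $\pi_A$.
Therefore $\varphi=\pi_B\circ\theta^{-1}|_A$, which is geometric by
Remark \ref{closure}.\erem

We recall Atiyah duality in the explicit form that we need. Let
$\rho:J\ra\PP^d$ be a torsor under a vector bundle with $J$ affine, and
let $\nu$ be a vector bundle on $J$ with
$\nu\oplus\rho^*T_{\PP^d}\cong\OO^m$. Let $P\subset\PP^d$ be a smooth
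closed subscheme, let $N$ be the normal bundle of $P'=\rho^{-1}(P)$ in
$J$, and let $\xi$ be a vector bundle on $P'$. Choose a vector bundle
$\xi'$ on $P'$ with $\xi'\oplus\xi\cong\nu|_{P'}\oplus N\oplus\OO^l$.

\begin{theorem}{\rm (\cite{Riou}, \cite[\S\S5, 6]{Hoy17})}\label{atiyah}
There is a map $T^{m}\ra\Th(\nu)$ in $\SH(k)$ such that the composite
$$\eta:\ T^{m+l}\ra\Th(\nu\oplus\OO^l)\ra\Th(\xi'\oplus\xi)\ra
\Th(\xi')\wedge\Th(\xi)$$
is a coevaluation, which exhibits $T^{-m-l}\wedge\Th(\xi')$ as the dual
of $\Th(\xi)$. Here the second map is the collapse along $P'\subset J$
followed by purity, and the third is induced by the diagonal of $P'$.
\end{theorem}

\begin{prop}\label{thomgood}
The Thom space of a vector bundle on a smooth projective scheme $P$ is
good.
\end{prop}
\bprf We first show that the Thom space of any vector bundle $\zeta$ on
$J$ is good. Filter $J$ by the open sets
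$J_i=\rho^{-1}(\PP^d\setminus\PP^{d-i-1})$, so that $J_{-1}=\emptyset$
and $J_d=J$. By purity, the pair $\Th(\zeta|_{J_i})/\Th(\zeta|_{J_{i-1}})$
is geometrically isomorphic to the Thom space of a vector bundle on
$\rho^{-1}(\A^{d-i})$. By the Quillen--Suslin theorem this scheme is an
affine space and the bundle is trivial. So the inclusion of one fibre is
a linear isomorphism from some $T^q$. Lemmas \ref{spheregood} and
\ref{extension} now show, by induction on $i$, that $\Th(\zeta)$ is
good.

In the notation of Theorem \ref{atiyah}, the first map of $\eta$ is
therefore geometric. The other two are geometric by construction, so
$\eta$ is geometric. Take for $\xi$ the pullback to $P'$ of the given
bundle. The two Thom spaces are related by a linear isomorphism, so it
suffices to treat $\Th(\xi)$. Let $\varphi:A\ra T^n\wedge\Th(\xi)$ be
any map from a pair. By duality there is a map
$\psi:A\wedge\Th(\xi')\ra T^{n+m+l}$ such that, up to permutations of
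the factors,
$$T^{m+l}\wedge\varphi=(\psi\wedge\id)\circ(\id\wedge\eta).$$
The permutations are morphisms of pairs, and $\psi$ is geometric by
Lemma \ref{spheregood}. Hence $\varphi$ is geometric.\erem

\subsection{The main theorem}
We denote by $\MGL$ the algebraic cobordism spectrum.

\begin{theorem}\label{main}
Let $k$ be a field of characteristic zero and let $E$ be a finite
motivic spectrum. The following are equivalent:\\
{\rm (a)} for some $n$, or equivalently for all large $n$, $T^n\wedge E$
is the suspension spectrum of a pointed smooth affine variety;\\
{\rm (b)} $H^{p,q}(E\wedge P_+,\Z)=0$ for all $p>2q$ and all smooth
projective $P$;\\
{\rm (c)} $\MGL^{p,q}(E\wedge P_+)=0$ for all $p>2q$ and all smooth
projective $P$.
\end{theorem}
\bprf By Remark \ref{largen}, (a) says that $E$ is realizable. All three
conditions are invariant under smashing with $T^{\pm1}$.

\textbf{(a) implies (b).} The motivic cohomology of a smooth scheme
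vanishes for $p>2q$ \cite[Theorem 19.3]{MVW}.

\textbf{(b) implies (c).} We use the slice filtration $f_t\MGL$, where
$f_0\MGL=\MGL$. By the theorem of Hopkins, Morel and Hoyois and the work
of Spitzweck \cite{Hoy15,Spi}, the slice $f_t\MGL/f_{t+1}\MGL$ is a
finite sum of copies of $T^t\wedge H\Z$, and $f_t\MGL$ is $t$-connective
for the homotopy $t$-structure. Fix $p>2q$. Since $E\wedge P_+$ is
finite and smooth schemes have finite Nisnevich cohomological dimension,
the group $(f_t\MGL)^{p,q}(E\wedge P_+)$ vanishes for large $t$. The
$t$-th slice contributes copies of $H^{p+2t,q+t}(E\wedge P_+,\Z)$, which
vanishes by (b). Descending induction on $t$ gives (c).

\textbf{(c) implies (a).} The spectra $\Sigma^{-a}E$, $a\geq0$, satisfy
(c), and one of them is realizable by Proposition \ref{desuspension}. By
descending induction on $a$, we may assume that $\Sigma^{-1}E$ is
realizable. So we may assume that $E=\Sigma\wt X$, where $X$ is a smooth
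affine variety with a rational point.

By Hironaka's theorem $X$ is open in a smooth projective variety $P$, of
dimension $d$ say. By Theorem \ref{atiyah} and the Thom isomorphism,
$$[\wt X,\ P_+\wedge\MGL]\cong\MGL^{2d,d}(\wt X\wedge
P_+)=\MGL^{2d+1,d}(E\wedge P_+)=0.$$
In particular the inclusion $\wt X\ra\wt P$, smashed with the unit of
$\MGL$, is zero. The spectrum $\MGL$ is a sequential colimit of spectra
$T^{-r}\wedge G$, where $G$ is the Thom space of the tautological bundle
of rank $r$ on a Grassmannian $\Gr$. Its unit comes from the inclusion
$T^r\ra G$ of one fibre. Since $\wt X$ is compact, we can choose $\Gr$
so that
\begin{equation}\label{null}
\wt X\wedge T^r\ra\wt P\wedge G\quad\mbox{is zero.}
\end{equation}

Let $\Omega\subset\Gr$ be an open cell containing the base point of this
fibre. The Thom space over $\Omega$ is equivalent to $T^r$. Since
$\Omega\subset\Gr$ and $X\times\Omega\subset P\times\Gr$ are open, the
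cofibres
$$K_0=\cof(T^r\ra G),\qquad K=\cof(X_+\wedge T^r\ra P_+\wedge G)$$
are spectra of pairs. In each case one takes the total space of the
tautological bundle, modulo the union of the complement of the zero
section and the part over the open set. The morphism $P\ra\pt$ induces a
morphism of pairs $K\ra K_0$. The splittings $X_+=\one\oplus\wt X$ and
$P_+=\one\oplus\wt P$, together with \eqref{null}, give
$$K\simeq K_0\oplus(\wt P\wedge G)\oplus(T^r\wedge E),$$
and the first projection is this morphism of pairs. Adding $G$, we get
$$K\oplus G\simeq K_0\oplus(P_+\wedge G)\oplus(T^r\wedge E).$$
Now $P_+\wedge G$ is a Thom space over the smooth projective variety
$P\times\Gr$, so the second projection is geometric by Proposition
\ref{thomgood}. Thus $T^r\wedge E$ is the fibre of a geometric map
$K\oplus G\ra K_0\oplus(P_+\wedge G)$. It is realizable by Proposition
\ref{fibre}.\erem

\begin{rem}{\rm Realizable spectra are finite, so Theorem \ref{main}
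describes all of them. By Thomason's theorem on dense subcategories
\cite[Theorem 2.1]{Tho}, a compact spectrum is finite if and only if its
class in the Grothendieck group of compact spectra lies in the subgroup
generated by the $T^n\wedge X_+$. For instance, if $E$ is any compact
spectrum satisfying (b), then $E\oplus\Sigma^{-1}E$ is
realizable.\erem}\end{rem}

\begin{rem}{\rm Condition (b) depends only on the motive of $E$. It is
the bound, for Bondarko's Chow weight structure \cite{Bon}, which is
satisfied by the motives of smooth varieties. It follows from (b) that
realizable spectra are closed under extensions, under fibres of
arbitrary stable maps, and under direct summands which are finite. For
example, let $\alpha$ be any element of the motivic stable stem
$\pi_{p,q}(\one)$. Then the two-cell spectrum $\Sigma^{-a}\cof(\alpha)$
is realizable for every $a\geq\max(0,p+1-2q)$.\erem}\end{rem}

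\section{Motivic spheres}\label{spheres}
Here $k$ is again any field and we work in $\Ho_\bullet(k)$. For the
spheres the construction of Section \ref{modifications} can be carried
out with hypersurfaces only, and then a single $\PP^1$-suspension
suffices. Define polynomials by the continuant recursion
$$p_0=x_0-1,\qquad p_1=x_0x_1-1,\qquad p_{r+1}=x_{r+1}p_r-p_{r-1}.$$
For $r\geq1$ let $Y_r=\{p_r=0\}\subset\A^{r+1}$ and
$W_r=\{p_r=p_{r-1}=0\}\subset Y_r$.

\begin{lemma}\label{continuant}
For $r\geq1$ the morphisms $p_r$ and $(p_r,p_{r-1})$ are transversal,
$W_r\cong\A^{r-1}$, and $\Sigma Y_r\simeq\Sigma\,\Gm^{\wedge r}$.
\end{lemma}
\bprf We have $Y_1=\Gm$, and $W_1$ is the reduced point $(1,1)$. Assume
the statement for $r$. Then $Y_{r+1}=Y(p_r,p_{r-1})$, with $c=1$. Lemma
\ref{Yfh} gives the transversality for $r+1$, the equality
$W_{r+1}=W_r\times\A^1$, and
$$\Sigma Y_{r+1}\simeq\A^{r+1}/Y_{r+1}\simeq T\wedge(Y_r/W_r)\simeq
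\Gm\wedge\Sigma Y_r.$$
This proves the statement for $r+1$.\erem

\begin{theorem}\label{sphereclass}
Let $i,j\geq0$. The sphere $S^i\wedge\Gm^{\wedge j}$ is equivalent to a
smooth scheme if and only if $1\leq i\leq j$, or $i=0$ and $j\leq1$. For
$1\leq i<j$ it is equivalent to the smooth affine hypersurface
\begin{equation}\label{hypersurface}
u_1v_1+\cdots+u_iv_i=p_{j-i}(x_0,\ldots,x_{j-i})
\end{equation}
of dimension $i+j$.
\end{theorem}
\bprf The spheres $S^0$ and $\Gm$ are smooth schemes. The cases $i=j$
and $i>j$ are in \cite{ADF}: the first sphere is $Q_{2i}$, and the
second has $H^{i+j,j}\neq0$ with $i+j>2j$.

Let $1\leq i<j$ and $r=j-i$. If $\{F=0\}\subset\A^m$ is a smooth
hypersurface, then $D(\A^m,\{F=0\})$ is the hypersurface $uv=F$.
Applying Proposition \ref{suspension} $i$ times, we find that
\eqref{hypersurface} is equivalent to $T^i\wedge Y_r$. Since $i\geq1$,
Lemma \ref{continuant} gives
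$$T^i\wedge Y_r\simeq T^i\wedge\Gm^{\wedge r}\simeq
S^i\wedge\Gm^{\wedge j}.$$

It remains to exclude $G=\Gm^{\wedge j}$ for $j\geq2$. This space is the
quotient of the Nisnevich sheaf of sets $\Gm^j$ by the union of the
subsheaves on which one coordinate is $1$. Its sections over a connected
smooth scheme are the base point and the $j$-tuples of units none of
which is identically $1$. Indeed this condition on a tuple is preserved
and reflected by dominant \'etale morphisms, so the description defines
a sheaf. This sheaf is $\A^1$-invariant, so it is already a motivic
space.

Suppose that $X\ra G$ is an equivalence with $X$ smooth. Since $j\geq2$,
we have $H^{0,0}(G,\Z)=\Z$ and $H^{1,1}(G,\Z)=k^\times$. Hence $X$ is
connected and all its units are constant. By the description above,
$X\ra G$ factors through $\pt$. Then $G$ is contractible, which is false
because it has sections other than the base point.\erem

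\begin{rem}{\rm The first of these spheres outside the range of the
quadrics is $S^1\wedge\Gm^{\wedge3}$. It is the fourfold
$$uv=x_0x_1x_2-x_0-x_2+1$$
in $\A^5$.\erem}\end{rem}

\begin{rem}{\rm The space $\Gm\wedge\Gm$ is finite and satisfies
\eqref{vanishing}, but by Theorem \ref{sphereclass} it is not a smooth
scheme. So \eqref{vanishing} does not characterize the smooth schemes
among finite motivic spaces before suspension.\erem}\end{rem}

\begin{thebibliography}{AHW2}

\bibitem[ADF]{ADF} A. Asok, B. Doran, J. Fasel, {\it Smooth models of
motivic spheres and the clutching construction}, Int. Math. Res. Not.
(2017).

\bibitem[AD\O]{ADO} A. Asok, A. Dubouloz, P. A. {\O}stv{\ae}r, {\it
Geometric models for algebraic suspensions}, Int. Math. Res. Not.
(2023).

\bibitem[AHW1]{AHW1} A. Asok, M. Hoyois, M. Wendt, {\it Affine
representability results in $\A^1$-homotopy theory, I: vector bundles},
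Duke Math. J. {\bf 166} (2017).

\bibitem[AHW2]{AHW2} A. Asok, M. Hoyois, M. Wendt, {\it Affine
representability results in $\A^1$-homotopy theory, II: principal
bundles and homogeneous spaces}, Geom. Topol. {\bf 22} (2018).

\bibitem[B]{Bon} M. V. Bondarko, {\it Weight structures vs.\
$t$-structures; weight filtrations, spectral sequences, and complexes
(for motives and in general)}, J. K-Theory {\bf 6} (2010).

\bibitem[C]{Cohn} P. M. Cohn, {\it Free rings and their relations},
second edition, Academic Press, 1985.

\bibitem[H1]{Hoy15} M. Hoyois, {\it From algebraic cobordism to motivic
cohomology}, J. Reine Angew. Math. {\bf 702} (2015).

\bibitem[H2]{Hoy17} M. Hoyois, {\it The six operations in equivariant
motivic homotopy theory}, Adv. Math. {\bf 305} (2017).

\bibitem[J]{Jou} J.-P. Jouanolou, {\it Une suite exacte de
Mayer--Vietoris en K-th\'eorie alg\'ebrique}, Lecture Notes in Math.
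{\bf 341}, Springer, 1973.

\bibitem[KZ]{KZ} S. Kaliman, M. Zaidenberg, {\it Affine modifications
and affine hypersurfaces with a very transitive automorphism group},
Transform. Groups {\bf 4} (1999).

\bibitem[MVW]{MVW} C. Mazza, V. Voevodsky, C. Weibel, {\it Lecture notes
on motivic cohomology}, Clay Math. Monogr. {\bf 2}, 2006.

\bibitem[MK]{MK} N. Mohan Kumar, {\it Complete intersections}, J. Math.
Kyoto Univ. {\bf 17} (1977).

\bibitem[MV]{MV} F. Morel, V. Voevodsky, {\it $\A^1$-homotopy theory of
schemes}, Publ. Math. IH\'ES {\bf 90} (1999).

\bibitem[R]{Riou} J. Riou, {\it Dualit\'e de Spanier--Whitehead en
g\'eom\'etrie alg\'ebrique}, C. R. Math. Acad. Sci. Paris {\bf 340}
(2005).

\bibitem[S]{Spi} M. Spitzweck, {\it Relations between slices and
quotients of the algebraic cobordism spectrum}, Homology Homotopy Appl.
{\bf 12} (2010).

\bibitem[T]{Tho} R. W. Thomason, {\it The classification of triangulated
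subcategories}, Compositio Math. {\bf 105} (1997).

\bibitem[V]{Voe} V. Voevodsky, {\it $\A^1$-homotopy theory}, Proceedings
of the ICM (Berlin, 1998), Doc. Math., Extra Vol. I.

\end{thebibliography}

\end{document}
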